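\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title{Topological rigidity of Zariski dense groups on flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Flag manifold, Anosov representation, topological conjugacy}

\begin{abstract}
Let $G$ be a split simple real Lie group of rank at least two, and $X$ its full flag manifold. We prove that a Zariski dense representation into $G$ whose limit set is not totally disconnected is determined among Zariski dense representations, up to an automorphism of $G$, by its topological action on $X$. Nothing is assumed about the covolume or about the regularity of the conjugacy, and a semi-conjugacy is enough. This applies to the Zariski dense Borel Anosov representations of all groups which are not virtually free, Hitchin representations included. The hypothesis on the limit set cannot be dropped. On projective space, rigidity holds unless the limit set is a hyperconvex curve. As an application, we answer a question of Barbot: a non-Hitchin Anosov representation of a surface group into $\PGL(3,\R)$ is determined by its topological actions on its two invariant M\"obius bands.
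\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of an adjoint simple algebraic group, split over $\R$ and of rank at least two. Let $X=G/B$ be its full flag manifold. The main example is $\PGL(n,\R)$, $n\geq 3$, acting on the complete flags of $\R^n$. Every representation $\rho:\Gamma\to G$ defines an action of $\Gamma$ on $X$, and we ask how much of $\rho$ can be read from the topological dynamics of this action.

In rank one, very little can be read. The small deformations of a convex cocompact Kleinian group are all conjugate by homeomorphisms of the sphere (\cite{marden}, \cite{sullivan}), and the deformation theory of these groups rests on this fact. Anosov representations (\cite{labourie}, \cite{GW}) are the higher rank counterpart of convex cocompact ones. Deforming them changes neither the action on the limit set (see also \cite{KKL}) nor the topology of the compact quotients of the domains of discontinuity built in \cite{GW}. One could thus expect a conjugacy on the whole flag manifold. A.~Gorodnik and R.~Spatzier suggest in \cite{GS} that the rank one examples should generalize to Zariski dense groups acting on flag manifolds.

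We show that a single non-trivial connected piece in the limit set prevents this. A \emph{semi-conjugacy} from $\rho$ to $\rho'$ on a space $Z$ is a continuous surjection $F:Z\to Z$ such that $F\circ\rho(\gamma)=\rho'(\gamma)\circ F$ for every $\gamma$.

\begin{thm}\label{main}
Let $\Gamma$ be any group, and let $\rho,\rho':\Gamma\to G$ have Zariski dense images. Assume that the limit set of $\rho(\Gamma)$ in $X$ is not totally disconnected. If there is a semi-conjugacy from $\rho$ to $\rho'$ on $X$, then $\rho'=\theta\circ\rho$ for some automorphism $\theta$ of $G$.

When $G$ is simply laced, for example $G=\PGL(n,\R)$, it is enough that the limit set in some partial flag manifold is not totally disconnected.
\end{thm}

When the limit set is all of $X$, as for a lattice, a conjugacy respects the whole Tits building. This is the mechanism of Mostow's theorem in higher rank (\cite{mostow}). In Theorem~\ref{main} the limit set may be a curve, and the group may have a large space of deformations.

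The limit set of an Anosov representation is homeomorphic to the boundary of the group, which is totally disconnected only for virtually free groups. The Anosov property and Zariski density are both open conditions. Hence:

\begin{cor}\label{anosov}
Let $\Gamma$ be a hyperbolic group which is not virtually free. Let $\rho:\Gamma\to G$ be Zariski dense and Borel Anosov or, if $G$ is simply laced, Anosov for some proper parabolic subgroup. Then the conclusion of Theorem~\ref{main} holds for $\rho$. Unless $\rho$ is locally rigid, there are representations arbitrarily close to $\rho$ which are not semi-conjugate to $\rho$ on $X$.
\end{cor}

For instance, two Zariski dense Hitchin representations which do not differ by an automorphism of $G$ never have conjugate actions on $X$. Their actions are not even topologically stable, unlike the boundary actions studied in \cite{BM} and \cite{CINS}. Free groups do have to be excluded: every $G$ contains an open set of Schottky groups which are all conjugate on $X$ (Appendix~A).

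On projective space the dynamics carries less information, and there is one exception. A subset of $P(\R^n)$ is \emph{hyperconvex} if any $n$ of its points span $\R^n$.

\begin{thm}\label{proj}
Let $V=\R^n$, $n\geq3$, and let $\rho,\rho':\Gamma\to\PGL(V)$ have Zariski dense images. Assume that the limit set of $\rho(\Gamma)$ in $P(V)$ is neither totally disconnected nor a hyperconvex circle. If there is a semi-conjugacy from $\rho$ to $\rho'$ on $P(V^*)$, then $\rho$ and $\rho'$ are conjugate in $\PGL(V)$.
\end{thm}

Our starting point was the paper \cite{barbot} of T.~Barbot. He attaches two invariant M\"obius bands $A$, $A^*$ in $X$ to every non-Hitchin Anosov representation of a closed surface group into $\PGL(3,\R)$. His Question~3 asks whether the actions on these bands determine the representation. They do.

\begin{thm}\label{bands}
Let $\rho,\rho'$ be non-Hitchin Anosov representations of a closed orientable surface group into $\PGL(3,\R)$. If the actions on $A$ and $A'$ are topologically conjugate, and so are the actions on $A^*$ and $(A')^*$, then $\rho$ and $\rho'$ are conjugate in $\PGL(3,\R)$. When both are irreducible, one of the two conjugacies suffices.
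\end{thm}

The closest earlier result that we know is Proposition~6.3 of \cite{barbot}, on linear actions of surface groups on the punctured plane. The rigidity theorems for Zariski dense groups in \cite{KO} and \cite{COZ} concern maps defined on the limit set only, but ask these maps to preserve circles or to be bi-Lipschitz.

The proof uses two classical ideas. The first is due to J.~Palis (\cite{palis}): an accidental intersection of invariant manifolds turns a ratio of logarithms of eigenvalues into a topological invariant. The second, used in \cite{KO} and \cite{COZ} among other places, is to apply Y.~Benoist's theorem on the limit cone to the pair $(\rho,\rho')$. In \S~\ref{modulus} we describe a configuration, called a crossing, which produces an accidental intersection for \emph{every} loxodromic conjugacy class at once. We then have to find a crossing. In \S~\ref{nocrossing} we show that a limit set without the simplest crossings is a circle, and in \S~\ref{full} a count of signs along this circle produces a crossing of another kind. Theorems~\ref{proj} and~\ref{bands} are proved in \S~\ref{projective} and \S~\ref{mobius}.

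\section{Definitions}

\subsection{Schubert varieties}

Let $\Delta$ be the set of simple roots and $W$ the Weyl group. Let $Z=G/Q$, with $B\subset Q\neq G$, be a flag manifold. Only $Z=X$ and $Z=P(V^*)$ will be used.

For $\xi\in X$, the orbits in $Z$ of the stabilizer of $\xi$ are the \emph{cells} of $\xi$. Their closures $Z_w(\xi)$ are the \emph{Schubert varieties} of $\xi$. They form a finite set, ordered by inclusion and graded by dimension. Since $Z_w(g\xi)=gZ_w(\xi)$, they depend continuously on $\xi$ for the Hausdorff topology.

Let $\lambda(g)$ be the Jordan projection of $g\in G$. For a linear form $\psi$ on the Cartan subspace we write $\psi(g)=\psi(\lambda(g))$. The element $g$ is \emph{loxodromic} if $\alpha(g)>0$ for all $\alpha\in\Delta$. It then has an attractive flag $g^+$ and a repulsive flag $g^-$, and we use the same symbols for their images in $Z$. Each cell of $g^+$ contains exactly one fixed point of $g$, and it is the basin of this point for $g^{-1}$.

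We call $g$ \emph{positive} if it is conjugate to $\exp\lambda(g)$. The square of a loxodromic element is positive.

\subsection{Divisors and panels}\label{panels}

For $\alpha\in\Delta$, let $V_\alpha$ be the fundamental representation attached to $\alpha$, on which $G$ acts projectively. The highest weight lines define equivariant maps
\[ v_\alpha:X\to P(V_\alpha),\qquad v_\alpha^*:X\to P(V_\alpha^*). \]
Those $v_\alpha^*$ which factor through $Z$ embed $Z$ in a product of projective spaces. For such an $\alpha$, and for $y\in P(V_\alpha)$, put
\[ D_\alpha(y)=\{z\in Z : \langle y\mid v_\alpha^*(z)\rangle=0\}. \]
The sets $D_\alpha(v_\alpha(\xi))$ are exactly the Schubert varieties of $\xi$ of codimension one. Expressions such as $|\langle y\mid v_\alpha^*(z)\rangle|$ are computed with unit vectors. When $\alpha$ is fixed, we drop it from the notation.

Let $\omega$ be the highest weight of $V=V_\alpha$. The weights $\omega$ and $\omega-\alpha$ have multiplicity one, and all the others are lower than $\omega-\alpha$. A loxodromic element $g$ decomposes $V$ into weight spaces. For $\mu\in W\omega$ we denote by $f_\mu\in V^*$ the coordinate of weight $\mu$ in this decomposition. In particular $v^*(g^-)=[f_\omega]$.

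The manifold $X$ has one equivariant fibration by circles for each simple root. The fibers are called \emph{panels}. The map $v^*_\alpha$ collapses the panels of all types but one, which we call \emph{$\alpha$-panels}, and it maps these isomorphically onto projective lines. An \emph{edge} is a $W$-translate $\{\mu,\nu\}$ of $\{\omega,\omega-\alpha\}$. For each edge there is an $\alpha$-panel, invariant under the centralizer of $g$, whose image is the line spanned by $f_\mu$ and $f_\nu$. The edge $\{\omega,\omega-\alpha\}$ gives the $\alpha$-panel through $g^-$.

\subsection{Zariski dense groups}

We need the following results of Y.~Benoist (\cite{benoist}) on a Zariski dense subgroup of a split semisimple real algebraic group:

-- It contains loxodromic elements. The closure of the set of their attractive flags, called the \emph{limit set}, is the only minimal invariant closed set in the full flag manifold. It is Zariski dense.

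-- The closed cone generated by the Jordan projections of the loxodromic elements, that is, the closure of the union of the rays through them, has non-empty interior.

From now on, and until \S~\ref{mobius}, $\rho$ and $\rho'$ have Zariski dense images. We write $g=\rho(\gamma)$ and $g'=\rho'(\gamma)$. Let $\Lambda\subset X$ be the limit set of $\rho(\Gamma)$, and put $L=L_\alpha=v_\alpha(\Lambda)$. Finitely many translates of a non-empty open subset of $\Lambda$ cover $\Lambda$, so such a subset is Zariski dense. In particular, \emph{no non-empty open subset of $L$ lies in a hyperplane.}

By Goursat's lemma, the Zariski closure of $(\rho,\rho')(\Gamma)$ is either $G\times G$ or the graph of an automorphism $\theta$. In both cases there are elements $\gamma$ for which $g$ and $g'$ are both loxodromic. We call such a $\gamma$ \emph{loxodromic}, and we call the flag $g^+$ \emph{periodic}. By minimality, the attractive flags of the conjugates of any one of them are dense in $\Lambda$.

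\begin{lem}\label{cone}
Let $\alpha\in\Delta$, and let $E\subset\Delta\times\R$ be finite. Assume that every loxodromic $\gamma$ satisfies $\alpha'(g')=\kappa\,\alpha(g)$ for some $(\alpha',\kappa)\in E$. Then $\rho'=\theta\circ\rho$ for an automorphism $\theta$, and the diagram symmetry induced by $\theta$ sends $\alpha$ to one of the roots $\alpha'$ occurring in $E$.
\end{lem}

\begin{proof}
The cone of $(\rho,\rho')(\Gamma)$ has non-empty interior in the Cartan subspace of the Zariski closure. Hence one of the linear forms $(a,a')\mapsto\alpha'(a')-\kappa\alpha(a)$ vanishes on this subspace. This rules out $G\times G$. The last assertion holds because proportional simple roots are equal.
\end{proof}

\subsection{Lines and crossings}

Fix $\alpha$. We use three families of circles in $Z$. Each has the form
\[ P(s)=Z_{w_1}(s_1)\cap\dots\cap Z_{w_k}(s_k), \]
where $s=(s_1,\dots,s_k)$ runs through a Zariski open subset of $X^k$. It is always understood that $s$ belongs to this subset.

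\smallskip
(I) $Z=X$, $k=1$, and $P(s)$ is the $\alpha$-panel through $s$.

(II) $Z=X$, $k=2$, the flags $s_1,s_2$ are opposite, and an edge is given. Write $s=(g^+,g^-)$ for a loxodromic element $g$ of $G$. Then $P(s)$ is the $\alpha$-panel attached to the edge in \S~\ref{panels}. It has the required form: it joins two fixed points which are consecutive in the Bruhat order, and the corresponding intersection of opposite Schubert varieties is an irreducible curve (\cite{richardson}).

(III) $G=\PGL(V)$, $V_\alpha=V=\R^n$, $Z=P(V^*)$ and $k=n-2$. The points $v(s_i)$ are independent, and $P(s)=\bigcap D(v(s_i))$.
\smallskip

In each case $v^*$ identifies $P(s)$ with a projective line. So for $y\in P(V)$, the set $P(s)\cap D(y)$ is either all of $P(s)$ or a single point. In the second case we denote this point by $\pi_s(y)$. The map $\pi_s$ is a linear projection, and its fibers lie in hyperplanes.

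We say that $s$ \emph{separates} two points if $\pi_s$ is defined at both and takes different values there. This is the non-vanishing of a $2\times2$ determinant, hence a Zariski open condition on $s$.

\begin{lem}\label{separate}
In the families {\rm(I)} and {\rm(III)}, any two distinct points $y,c$ of $P(V)$ are separated by some $s$.
\end{lem}

\begin{proof}
This is clear for (III). For (I), the rational function $\langle c\mid v^*(x)\rangle/\langle y\mid v^*(x)\rangle$ on $X$ is not constant, because $v^*(X)$ spans $V^*$. If no $\alpha$-panel separated $y$ from $c$, this function would be constant along the panels of all types. This is impossible, since the directions of the panels generate $TX$ under Lie brackets.
\end{proof}

A \emph{continuum} is a compact connected set with more than one point.

\begin{defin}
A \emph{crossing} is a triple $(s,y,C)$, where $s\in\Lambda^k$, $C\subset L$ is a continuum and $y\in L\setminus C$, such that $\pi_s$ is defined on $C\cup\{y\}$ and $\pi_s(C)$ is a proper arc of $P(s)$ containing $\pi_s(y)$ in its interior.

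The crossing is \emph{effective} if the $s_i$ are periodic and if, for every $y_0\in L$ close to $y$ and every $c\in C$, one can separate $y_0$ from $c$ by replacing a single entry of $s$ by a suitable flag of $X$.
\end{defin}

A crossing remains a crossing when $s$ and $y$ are slightly moved in $\Lambda^k$ and $L$.

\begin{lem}\label{effective}
If the family {\rm(I)} or {\rm(III)} has a crossing, it has an effective one.
\end{lem}

\begin{proof}
Move the $s_i$ to periodic flags. For (I), apply Lemma~\ref{separate}. For (III), the plane spanned by $y_0$ and $c$ is not contained in the span of the $v(s_i)$. Hence $y_0$, $c$ and some $n-3$ of the $v(s_i)$ are independent. Change the remaining entry so as to get a basis of $V$.
\end{proof}

\section{The invariant carried by a crossing}\label{modulus}

In this section $F$ is a semi-conjugacy from $\rho$ to $\rho'$ on $Z$.

\begin{lem}\label{cells}
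Let $\gamma$ be loxodromic. Then $F$ maps each cell of $g^+$ onto a cell of $(g')^+$ of the same dimension, and the first cell is the full preimage of the second. The same holds for Schubert varieties. Moreover, for every $c\in L$, the set $F(D(c))$ is a Schubert variety of some flag.
\end{lem}

\begin{proof}
The map $F$ sends the fixed points of $g$ to fixed points of $g'$, and it sends basins into basins. Since $F$ is onto, the induced map on fixed points is onto, hence bijective. So each cell is mapped onto a cell, of which it is the full preimage. By compactness, closures are mapped onto closures. We get an order preserving permutation of a finite ordered set. Such a permutation is an automorphism, so it preserves the grading.

Finally, $D(c)$ is a Hausdorff limit of Schubert varieties of periodic flags. Hence $F(D(c))$ is a Hausdorff limit of Schubert varieties, and is itself one.
\end{proof}

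The next lemma says that, across the divisor of a periodic flag, $F$ raises distances to a definite power.

\begin{lem}\label{exponent}
Let $\gamma$ be loxodromic and $y=v_\alpha(g^+)$. Write $F(D_\alpha(y))=D_{\alpha'}(y')$ with $y'=v_{\alpha'}((g')^+)$. Let $x\in D_\alpha(y)$ lie in a cell of $g^+$ of codimension one, and let $x_m\to x$ with $x_m\notin D_\alpha(y)$. Put
\[ r_m=|\langle y\mid v_\alpha^*(x_m)\rangle|,\qquad r'_m=|\langle y'\mid v^*_{\alpha'}(F(x_m))\rangle|. \]
Then $r'_m>0$, and $\log r'_m/\log r_m$ tends to $\alpha'(g')/\alpha(g)$.
\end{lem}

\begin{proof}
Put $N_m=-\log r_m/\alpha(g)$. We claim that, for any sequence of integers $n_m\to+\infty$,
\begin{equation}\label{escape}
g^{-n_m}x_m\to g^-\iff n_m-N_m\to+\infty .
\end{equation}
The point $x$ lies on no other divisor of $g^+$. Hence the convergence always holds in the factors $P(V_\beta^*)$ with $\beta\neq\alpha$. In $V_\alpha^*$, the component of $v^*(x_m)$ along $f_\omega$ is comparable to $r_m$. The component along $f_{\omega-\alpha}$ is bounded away from zero, since $x$ is in the cell of codimension one. Relative to the first component, $g^{-n}$ multiplies the second by $\pm e^{-n\alpha(g)}$, and the remaining ones by $o(e^{-n\alpha(g)})$. This proves (\ref{escape}).

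By Lemma~\ref{cells}, the points $F(x_m)$ and $F(x)$ satisfy the same hypotheses for $g'$. So (\ref{escape}) holds for them, with $N'_m=-\log r'_m/\alpha'(g')$. By the same lemma applied to $\gamma^{-1}$, the only preimage of $(g')^-$ is $g^-$. Therefore $g^{-n_m}x_m\to g^-$ if and only if $(g')^{-n_m}F(x_m)\to(g')^-$. Taking for $n_m$ the integer parts of $(1+\varepsilon)N_m$ and of $(1+\varepsilon)N'_m$, we get $N'_m/N_m\to1$.
\end{proof}

We will apply this to sequences which are defined algebraically. Their rates belong to a finite list.

\begin{lem}\label{rates}
Let $Y$ and $\Sigma\subset X\times Y\times\R$ be semi-algebraic sets. There is a finite set $\Psi$ of linear forms on the Cartan subspace with the following property. Let $h\in G$ be positive, let $\eta\in X$ and $p\in Y$, and for all large $m$ let $r_m>0$ be an isolated point of the fiber of $\Sigma$ over $(h^m\eta,p)$. Then every subsequence of $-\frac1m\log r_m$ has a further subsequence which tends to $\psi(h)$ for some $\psi\in\Psi$.
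\end{lem}

\begin{proof}
Write $h=bab^{-1}$ with $a=\exp\lambda(h)$, and use the simple root characters as coordinates for $a$. The condition $(bab^{-1}\eta,p,r)\in\Sigma$ is semi-algebraic in $(a,r,b,\eta,p)$. It is therefore decided by the signs of finitely many polynomials, whose degrees are bounded by some $d$ depending only on $\Sigma$.

Freeze $b,\eta,p$. Since $r_m$ is isolated, one of these polynomials satisfies $Q(a^m,r_m)=0$ and $Q(a^m,\cdot)\not\equiv0$. After extraction, $Q$ does not depend on $m$. The coefficient of $r^i$ in $Q(a^m,r)$ is a finite sum of real exponentials in $m$. It is either identically zero or equivalent to $c_ie^{m\chi_i(h)}$, where $c_i\neq0$ and $\chi_i$ is a sum of at most $d$ simple roots.

In a vanishing sum of at most $d+1$ terms, the two largest terms are comparable. After another extraction, $r_m^{i-j}$ is thus comparable to $e^{m(\chi_j-\chi_i)(h)}$ for some $i\neq j$. Take for $\Psi$ the set of all possible forms $(\chi_i-\chi_j)/(i-j)$.
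\end{proof}

\begin{prop}\label{key}
If one of the three families has an effective crossing, then $\rho'=\theta\circ\rho$ for an automorphism $\theta$ of $G$. For the family {\rm(III)}, this automorphism is inner.
\end{prop}

\begin{proof}
Let $(s,y,C)$ be the crossing. Write $s_i=g_i^+$, where $\gamma_i$ is loxodromic and $g_i,g'_i$ are positive. The elements $\gamma_1,\dots,\gamma_k$ are now fixed.

Consider the flags $\xi$ which have a Schubert variety of codimension at least two meeting the curve $P(s)$. They form a closed semi-algebraic subset of $X$ of positive codimension. Let $U$ be the set of flags $\xi\in\Lambda$ outside this subset for which $v(\xi)$ is close to $y$. It is open in $\Lambda$ and not empty.

Let $\gamma$ be \emph{any} loxodromic element. Conjugating it in $\Gamma$ changes neither $\lambda(g)$ nor $\lambda(g')$, so we can assume $g^+\in U$. Put $y_0=v(g^+)$. Since $\pi_s(C)$ is a neighborhood of $\pi_s(y)$, there is a point $c\in C$ such that
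\[ \pi_s(c)=\pi_s(y_0). \]
Call this point $x$. It belongs to $D(y_0)$ and, by the choice of $U$, to a cell of $g^+$ of codimension one.

Let $j$ be an index given by the effectiveness for the pair $(y_0,c)$. Choose a periodic flag $\eta$, opposite to $g_j^-$, such that $y_0$ and $c$ are separated when $s_j$ is replaced by $\eta$. This is possible since both conditions are Zariski open. Let $s(m)$ be obtained by replacing $s_j$ by $g_j^m\eta$. Its entries are periodic, and $s(m)$ tends to $s$ exponentially fast.

A polynomial which does not vanish at $\eta$ restricts, along the orbit $g_j^m\eta$, to a non-zero finite sum of real exponentials. Hence $s(m)$ separates $y_0$ from $c$ for all large $m$. So the points $x_m=\pi_{s(m)}(c)$ lie outside $D(y_0)$, and they tend to $x$ exponentially fast. Define $\alpha'$, $r_m$ and $r'_m$ as in Lemma~\ref{exponent}.

By definition, $x_m$ is the only point of $D(c)\cap\bigcap_iZ_{w_i}(s_i(m))$. By Lemma~\ref{cells}, each $Z_{w_i}(s_i(m))$ is the full preimage of its image. Therefore
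\[ \{F(x_m)\}=F(D(c))\cap\bigcap_i F\bigl(Z_{w_i}(s_i(m))\bigr). \]
The right-hand side is again an intersection of $k+1$ Schubert varieties. One of them is the image under $(g'_j)^m$ of the Schubert variety $F(Z_{w_j}(\eta))$. The others do not depend on $m$.

For given types of Schubert varieties and a given root $\beta$, consider the condition ``$r=|\langle u\mid v^*_\beta(z)\rangle|$ for some $z$ in the intersection''. It is semi-algebraic in $r$, $u$ and the $k+1$ flags. There are finitely many choices of types and roots. So Lemma~\ref{rates} applies to both $r_m$ and $r'_m$, with a finite set $\Psi$ which does not depend on $\gamma$. After extraction,
\[ -\tfrac1m\log r_m\to\psi(g_j)>0,\qquad -\tfrac1m\log r'_m\to\psi'(g'_j), \]
with $\psi,\psi'\in\Psi$. Lemma~\ref{exponent} now gives
\[ \frac{\alpha'(g')}{\alpha(g)}=\frac{\psi'(g'_j)}{\psi(g_j)} . \]
The right-hand side belongs to a finite set which does not depend on $\gamma$. We conclude by Lemma~\ref{cone}.

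In the family (III), a flag has only one Schubert variety of codimension one, so $\alpha'=\alpha$. The diagram symmetry of $\theta$ then fixes an end of the Dynkin diagram. It is therefore trivial, and $\theta$ is inner.
\end{proof}

\section{Limit sets without crossings}\label{nocrossing}

The following proposition involves only $\rho$. It is in the spirit of Mairhuber's theorem on Chebyshev systems (\cite{mairhuber}).

\begin{prop}\label{circle}
Consider the family {\rm(I)} or {\rm(III)}. Assume that it has no crossing, and that $L$ contains a continuum. Then:
\begin{enumerate}
\item no continuum of $L$ lies in a hyperplane;
\item $L$ is homeomorphic to a circle;
\item for every loxodromic $\gamma$, the hyperplane $v^*(g^-)$ meets $L$ only at $v(g^-)$;
\item for every $s\in\Lambda^k$, the map $\pi_s$ is injective on the part of $L$ where it is defined.
\end{enumerate}
\end{prop}

\begin{proof}
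Call a continuum $C\subset L$ \emph{small} for $s$ if $\pi_s$ is defined on $C$ and $\pi_s(C)\neq P(s)$. Let $J$ be the interior of $\pi_s(C)$. The absence of crossings means that, for every small $C$,
\begin{equation}\label{inside}
L\cap\pi_s^{-1}(J)\subset C .
\end{equation}

Every continuum contains continua of arbitrarily small diameter through any of its points. So it contains one, say $C$, which is small for some $s\in\Lambda^k$. By Lemma~\ref{separate} we can move $s$ slightly so that it separates two points of $C$. Then $J$ is not empty, and by (\ref{inside}) the set $C$ has non-empty interior in $L$. This proves (1). In particular, $J$ is never empty.

\smallskip
\emph{Fact: if $C$ is small for $s$, then $\pi_s:L\cap\pi_s^{-1}(J)\to J$ is a homeomorphism.}

Identify $J$ with a real interval, and let $[a-\varepsilon,a+\varepsilon]\subset J$. The compact set $C\cap\pi_s^{-1}[a-\varepsilon,a+\varepsilon]$ has a connected component $C_\varepsilon$ which meets both extreme levels. Otherwise it would split into two disjoint closed sets, one missing the lower level and the other missing the upper level, and this would disconnect $C$.

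By (\ref{inside}), $C_\varepsilon$ contains $L\cap\pi_s^{-1}(a-\varepsilon,a+\varepsilon)$. Hence the $C_\varepsilon$ are nested, and their intersection is the fiber $L\cap\pi_s^{-1}(a)$. This fiber is thus compact and connected. It lies in a hyperplane, so by (1) it is a point. Our map is therefore a continuous bijection. It is proper by (\ref{inside}), and the Fact follows.
\smallskip

So some open subset of $L$ is an interval. By minimality, $L$ is a compact $1$-manifold. Let $\gamma$ be loxodromic, and let $L_0\subset L$ be the complement of the hyperplane $v^*(g^-)$. The set $L_0$ is open and dense in $L$, and it is the basin of $v(g^+)$. It is the union of the backward iterates of a small arc around $v(g^+)$, hence it is connected. It follows that $L$ is a circle and that $L\setminus L_0$ has at most one point. This point is $v(g^-)$. We have proved (2) and (3).

Finally, let $\pi_s$ be defined at $y\in L$, and let $C$ be a small arc with $y$ in its interior. By (1), $\pi_s$ is constant on neither half of $C$. If $\pi_s(y)$ were an end of $\pi_s(C)$, the nearby values in $J$ would be taken on both halves, contrary to the Fact. Hence $\pi_s(y)\in J$, and by the Fact no other point of $L$ has the same image.
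\end{proof}

\section{Rigidity on the full flag manifold}\label{full}

We prove Theorem~\ref{main}. Assume, by contradiction, that there is a semi-conjugacy on $X$ and that $\rho'$ is not of the form $\theta\circ\rho$. By Proposition~\ref{key} and Lemma~\ref{effective}, for every simple root, the family (I) has no crossing and the families (II) have no effective crossing.

\subsection{Choice of a root}

Let $C\subset\Lambda$ be a continuum. For some $\beta\in\Delta$, the set $v_\beta(C)$ is not a point. It then spans $V_\beta$, by Proposition~\ref{circle}(1).

Suppose that $v_\alpha(C)$ is a point for some $\alpha$. The unipotent radical of the stabilizer of this point fixes every flag of $C$. It therefore acts trivially on $V_\beta$, which is impossible since $G$ is simple. Hence \emph{every} $L_\alpha$ contains a continuum.

We choose $\alpha$ as follows:

-- if the Dynkin diagram has a single bond, $\alpha$ is an end of such a bond;

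-- in type $B_2$, $V_\alpha$ is the symplectic representation of dimension $4$;

-- in type $G_2$, $V_\alpha$ is the orthogonal representation of dimension $7$.

Under the weaker hypothesis of the simply laced case, some $L_\alpha$ contains a continuum. We keep this $\alpha$, which is an end of a single bond. In all cases Proposition~\ref{circle} applies, and $L=L_\alpha$ is a circle.

\subsection{Signs along the circle}

Fix a loxodromic $\gamma$ which is a square. The points $v(g^\pm)$ cut $L$ into two open arcs $I_+$ and $I_-$. The element $g$ is positive and preserves each of them. Let $f_\mu$ be the coordinates attached to $g$.

By Proposition~\ref{circle}(3), $f_\omega$ does not vanish on $I_+\cup I_-$. Neither does the coordinate of lowest weight, by the same statement for $\gamma^{-1}$. The projection $\pi_{g^-}$ of the family (I) is given by $f_{\omega-\alpha}/f_\omega$. It is injective on $L\setminus\{v(g^-)\}$ and vanishes at $v(g^+)$. So $f_{\omega-\alpha}$ does not vanish on $I_+\cup I_-$ either.

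Choose points $y_\pm\in I_\pm$ which are images of periodic flags and at which no $f_\mu$ vanishes.

\begin{lem}\label{signs}
Let $\{\mu,\nu\}$ be an edge such that $f_\mu$ does not vanish on $I_+\cup I_-$. Then $f_\nu/f_\mu$ has opposite signs at $y_+$ and $y_-$.
\end{lem}

\begin{proof}
Put $r=f_\nu/f_\mu$. This is the projection $\pi_s$ of the family (II) attached to the edge, for $s=(g^+,g^-)$. We have $r\circ g=e^{(\nu-\mu)(g)}r$, and the factor is not $1$ since $\nu-\mu$ is a root. Hence the interval $r(I_+)$ contains all the positive multiples of $r(y_+)$.

If $r(y_-)$ had the same sign as $r(y_+)$, a long enough compact arc $C\subset I_+$ would give a crossing $(s,y_-,C)$. Let us check that it would be effective. The entries of $s$ are periodic. Let $y_0\in I_-$ and $c\in C$. These points are separated by the $\alpha$-panel through $g^-$. When $\xi$ runs through the flags opposite to $g^-$, the panels $P(\xi,g^-)$ form an orbit of the stabilizer of $g^-$ in the flag manifold of $\alpha$-panels. The closure of such an orbit contains the panel through $g^-$. Separation is an open condition, so some pair $(\xi,g^-)$ separates $y_0$ from $c$. This contradicts the absence of effective crossings.
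\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

Assume first that $\alpha$ is joined to $\beta$ by a single bond. Applying $s_\beta$, and then $s_\alpha$, to the basic edge, we find the three edges
\[ \{\omega,\ \omega-\alpha\},\qquad\{\omega,\ \omega-\alpha-\beta\},\qquad\{\omega-\alpha,\ \omega-\alpha-\beta\}. \]
By Lemma~\ref{signs}, each of the three ratios in the identity
\[ \frac{f_{\omega-\alpha}}{f_\omega}\cdot\frac{f_{\omega-\alpha-\beta}}{f_{\omega-\alpha}}=\frac{f_{\omega-\alpha-\beta}}{f_\omega} \]
has opposite signs at $y_+$ and $y_-$. This is absurd.

In types $B_2$ and $G_2$, the edges form a square and a hexagon respectively, in which $\omega$ and $-\omega$ are opposite vertices. Consider the path from $\omega$ to $-\omega$ through $\omega-\alpha$. It has length $\ell=2$ in the square and $\ell=3$ in the hexagon. Each of its edges contains one of the weights $\omega$, $\omega-\alpha$, $-\omega$. By Lemma~\ref{signs}, the signs of $f_{-\omega}/f_\omega$ at $y_+$ and $y_-$ differ by the factor $(-1)^\ell$.

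We now compute this factor from the invariant bilinear form $b$ of $V$. Arguments of this kind go back to \cite{cones}; see also \cite{KN}. We have $b(p,q)=\epsilon\, b(q,p)$, with $\epsilon=-1$ in type $B_2$ and $\epsilon=1$ in type $G_2$. Up to constants, $f_\omega=b(v(g^-),\cdot)$ and $f_{-\omega}=b(v(g^+),\cdot)$.

Take the arc of $L$ which runs through $v(g^+)<y_+<v(g^-)<y_-$ in this order, and lift it continuously to $V\setminus\{0\}$. By Proposition~\ref{circle}(3), $b(p,q)\neq0$ when $p\neq q$ and one of them is the image of a periodic flag. Moving one point at a time, we see that $b(p,q)$ has the same sign for all pairs $p<q$ among our four points. Hence $b(v(g^+),\cdot)/b(v(g^-),\cdot)$ has sign $\epsilon$ at $y_+$ and is positive at $y_-$.

We get $\epsilon=(-1)^\ell$, which is false in both types. Theorem~\ref{main} is proved.\qed

\section{Rigidity on projective space}\label{projective}

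\begin{proof}[Proof of Theorem~\ref{proj}]
Assume that $\rho$ and $\rho'$ are not conjugate. By Proposition~\ref{key} and Lemma~\ref{effective}, the family (III) has no crossing. By Proposition~\ref{circle}, $L$ is a circle. We show that it is hyperconvex.

If it is not, let $y_1,\dots,y_j$ be a minimal dependent set of distinct points of $L$, with $3\leq j\leq n$. Complete $y_2,\dots,y_j$ to a family of independent points $y_2,\dots,y_n$ of $L$. Choose $s\in\Lambda^{n-2}$ above $(y_3,\dots,y_n)$. Then $\pi_s$ is defined at $y_1$ and $y_2$, and it sends both to the hyperplane spanned by $y_2,\dots,y_n$. This contradicts Proposition~\ref{circle}(4).
\end{proof}

\begin{rem}
For an Anosov representation of a closed orientable surface group into $\mathrm{PSL}(n,\R)$, the limit curve is hyperconvex exactly when the representation is Hitchin (\cite{labourie}, \cite{guichard}). The exception is already needed for $n=3$. A Hitchin representation then divides a strictly convex domain with $C^1$ boundary. The action on the closed domain is conjugate to the action on the compactified hyperbolic plane, and a point outside the domain is determined by the pair of tangent lines through it. So all these actions on the projective plane are topologically conjugate.
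\end{rem}

\section{The actions on Barbot's M\"obius bands}\label{mobius}

Here $\Gamma$ is a closed orientable surface group, $V=\R^3$, and $\rho,\rho'$ are Anosov and not Hitchin. They may be reducible.

Write the boundary map of $\rho$ as $t\mapsto(p_t,l_t)$, for $t\in\partial\Gamma$. Here $p_t$ is a point of the line $l_t$, and $p_s\notin l_t$ for $s\neq t$. The curve $L=\{p_t\}$ is not contractible in $P(V)$ (\cite[Lemma 6.5]{barbot}). Let $T$ be the set of flags $(p,l)$ with $p\in L$. The band $A$ is the complement in $T$ of the flags $(p_t,l_t)$. It fibers over $\partial\Gamma$, with fibers $A_t\simeq\R$. The band $A^*$ is defined dually. We use primes for the objects attached to $\rho'$.

\begin{lem}\label{chord}
Let $O\subset\partial\Gamma$ be dense. There are distinct $a,b\in O$ such that the line $p_ap_b$ contains a third point of $L$. In particular, $L$ is not hyperconvex.
\end{lem}

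\begin{proof}
Lift $L$ to a curve $\tilde p:\R\to V\setminus\{0\}$ with $\tilde p(t+1)=-\tilde p(t)$. For $a<b<c<a+1$, put $d(a,b,c)=\det(\tilde p(a),\tilde p(b),\tilde p(c))$. If the lemma is false, $d$ does not vanish when two of its arguments lie over $O$. Moving one argument at a time, we see that $d$ has constant sign on the triples over $O$. But $d(b,c,a+1)=-d(a,b,c)$.
\end{proof}

\begin{lem}\label{descend}
Let $F:A\to A'$ be a topological conjugacy. Then $F(A_t)=A'_t$, and $F(p_t,p_tp_s)=(p'_t,p'_tp'_s)$ for all $s\neq t$. Moreover, $F$ induces a topological conjugacy on $P(V^*)$.
\end{lem}

\begin{proof}
Let $\gamma\neq1$ have repulsive point $s\in\partial\Gamma$. It has two fixed points in $A$. Their stable sets are $A_s$ and $B_s=\{(p_t,p_tp_s):t\neq s\}$. So $F(A_s)$ is $A'_s$ or $B'_s$.

In the second case, $F(A_a)=B'_a$ for every $a$ in the dense set $O=\Gamma s$. The sets $B'_a$, $a\in O$, are then pairwise disjoint, which contradicts Lemma~\ref{chord} for $\rho'$. Hence $F(A_s)=A'_s$ and $F(B_s)=B'_s$. The first two assertions follow by continuity.

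Since $F$ is proper and respects the fibers, it extends to a homeomorphism $T\to T'$. The map $(p,l)\mapsto l$ from $T$ to $P(V^*)$ is onto, because every line meets the non-contractible curve $L$. Two distinct flags of $T$ have the same image exactly when they are of the form $(p_t,p_tp_s)$ and $(p_s,p_tp_s)$. So $F$ descends to an equivariant homeomorphism of $P(V^*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bands}]
\emph{The irreducible case.} If $\rho$ is irreducible, it is strongly irreducible (\cite[Proposition 4.8]{barbot}). It preserves no conic, since it is not Hitchin. Hence it is Zariski dense. So if $\rho$ and $\rho'$ are both irreducible, Lemmas~\ref{chord} and~\ref{descend} and Theorem~\ref{proj} show that a conjugacy on $A$ makes them conjugate. The same holds for $A^*$, by duality.

\emph{The reducible case.} With both conjugacies, the actions are conjugate on $P(V^*)$ and on $P(V)$. So if one of the representations fixes a point in one of these planes, the other does too. Up to duality, we can assume that both fix a point of $P(V)$. After a conjugation in $\PGL(V)$, they act on $V=\R^2\oplus\R$ by
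\[ (w,z)\mapsto(m_\gamma w,\ z+\tau_\gamma(w)),\qquad (w,z)\mapsto(m'_\gamma w,\ z+\tau'_\gamma(w)). \]
By \cite[Proposition 6.4]{barbot}, the action on $P(V)$ is topologically conjugate to the one with $\tau=0$. By \cite[Proposition 6.3]{barbot}, the topological action on $\R^2\setminus\{0\}$ determines $m$ up to linear conjugacy. So we can assume $m=m'$. The curves $L$ and $L'$ are the graphs of homogeneous functions $\delta,\delta'$ on $\R^2$.

If $L$ is a line, then $\rho$ fixes a point of $P(V^*)$. So does $\rho'$, and both are conjugate to the representation with $\tau=0$. We now assume that $L$ is not a line.

The lines which avoid the fixed point are the graphs of linear forms on $\R^2$. In these terms, $A_t$ and $A'_t$ are parallel affine lines of $(\R^2)^*$, and $\rho(\gamma)$, $\rho'(\gamma)$ are affine maps with the same linear part. Fix $t$. The restriction $F_t:A_t\to A'_t$ is monotone, and the chords $p_tp_s$ fill a non-trivial interval of $A_t$. Hence $F_t$ has a finite derivative $\kappa$ at some chord $p_tp_s$.

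Choose $\gamma_n$ such that $\gamma_n^{-1}$ tends to $s$ along the geodesic from $t$ to $s$. After extraction, $(\gamma_nt,\gamma_ns)$ tends to a pair of distinct points $(t_\infty,s_\infty)$. The images of our chord under $\rho(\gamma_n)$ thus converge in $A$. By the Anosov property, $\rho(\gamma_n)$ expands $A_t$ by a factor which tends to infinity. It follows that the limit $F_{t_\infty}$ of the maps $F_{\gamma_nt}=\rho'(\gamma_n)F_t\,\rho(\gamma_n)^{-1}$ is affine with slope $\kappa$. In particular $\kappa\neq0$.

The set of $t$ for which $F_t$ is affine with slope $\kappa$ is closed and invariant, so it is all of $\partial\Gamma$. By Lemma~\ref{descend}, the chord of the graph of $\delta'-\kappa\delta$ between $t$ and $s$ does not depend on $s$. In other words, $\varphi=\delta'-\kappa\delta$ is linear. The linear map $(w,z)\mapsto(w,\kappa z+\varphi(w))$ sends $p_t$ to $p'_t$ for all $t$. Since $L$ contains a projective frame, this map conjugates $\rho$ to $\rho'$.
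\end{proof}

\section{Open questions}

Question~1 of \cite{barbot}, on the topology of the quotient flag manifold, was answered in \cite{BCP}. Our method says nothing about Question~2 of \cite{barbot}, on the connected components of the space of Anosov representations. It also leaves the following questions.

\smallskip
\noindent{\bf Question 1.} \emph{Does Theorem~\ref{main} hold in groups which are not split, for instance for surface groups in $\PGL(3,\mathbb C)$?}
\smallskip

In that example the panels are $2$-spheres, and the projection of a continuum need not have interior.

\smallskip
\noindent{\bf Question 2.} \emph{Is a continuum in a partial limit set enough in every split group?}
\smallskip

A positive answer would cover all Zariski dense maximal representations into $\mathrm{Sp}(2n,\R)$.

\section*{Appendix A: flexible Schottky groups}

Let $\Gamma$ be free on $a,b$. We prove that \emph{there is a non-empty open subset of $\mathrm{Hom}(\Gamma,G)$ whose elements all have topologically conjugate actions on $X$.} Zariski dense representations are dense in such a set, and the orbits of $\mathrm{Aut}(G)$ have only half its dimension. So Theorem~\ref{main} fails without the hypothesis on the limit set. The use of the distance between whole orbits, below, is borrowed from J.~Robbin (\cite{robbin}).

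\subsection*{An adapted metric}
Put $S=\{a^{\pm1},b^{\pm1}\}$. By Sard's theorem we can choose four pairwise opposite flags $\xi_s$, $s\in S$, whose cells are in general position. Let $\mathfrak n_s$ be the nilpotent radical of the Lie algebra of the stabilizer of $\xi_s$. General position means that, at each $x\in X$, the annihilators in $T^*_xX$ of the four spaces $\mathfrak n_s\cdot x$ are in direct sum.

Fix auxiliary norms. Let $C_s(\varepsilon)$ be the cone of covectors $\phi$ such that $|\phi(\zeta\cdot x)|\leq\varepsilon|\phi||\zeta|$ for all $\zeta\in\mathfrak n_s$. There are a Riemannian metric and an $\varepsilon>0$ such that
\begin{equation}\label{ortho}
|\langle\phi,\phi'\rangle|\leq\tfrac1{10}\Vert\phi\Vert\Vert\phi'\Vert
\end{equation}
for covectors $\phi\in C_s(\varepsilon)$ and $\phi'\in C_{s'}(\varepsilon)$ at the same point, with $s\neq s'$. Indeed, an inner product which makes the four annihilators at $x$ orthogonal has this property near $x$, for small $\varepsilon$. By the Cauchy--Schwarz inequality, the property survives when such inner products on $T^*X$ are glued by a partition of unity. We identify vectors with covectors, and we embed $X$ isometrically in some $\R^p$.

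Consider the representations for which $\Ad\rho(s)^{-1}$ has norm less than $\varepsilon_1$ on $\mathfrak n_s$, for all $s\in S$. They form an open set. It is not empty: take for $\rho(a)$ and $\rho(b)$ high powers of loxodromic elements, so that $\rho(s)^+=\xi_s$. We show that, if $\varepsilon_1$ is small, the actions along any smooth path $\rho=\rho_\tau$, $0\leq\tau\leq1$, in this set are conjugate.

\subsection*{An equivariant vector field}
Put $u_s=\dot\rho(s)\rho(s)^{-1}$, seen as a vector field on $X$. For $x\in X$, put $x_\gamma=\rho(\gamma)^{-1}x$. We look for vectors $Y_\gamma\in T_{x_\gamma}X$ such that
\begin{equation}\label{linear}
Y_{\gamma s}=D\rho(s)^{-1}\bigl(Y_\gamma-u_s(x_\gamma)\bigr).
\end{equation}
For an edge $e=\{\gamma,\gamma s\}$ of the Cayley tree, let $N_e\subset T_{x_\gamma}X\oplus T_{x_{\gamma s}}X$ be the orthogonal of the graph of $D\rho(s)^{-1}$. Let $\Pi_e$ be the orthogonal projection onto $N_e$. Then (\ref{linear}) reads $\Pi_e(Y_\gamma,Y_{\gamma s})=b_e$, where $b_e=\Pi_e(u_s(x_\gamma),0)$. The vector $b_e$ does not depend on the orientation of $e$.

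Let $(\phi,\phi_1)$ be a unit vector of $N_e$, and let $\zeta\in\mathfrak n_s$. Then
\[ \phi(\zeta\cdot x_\gamma)=-\phi_1\bigl((\Ad\rho(s)^{-1}\zeta)\cdot x_{\gamma s}\bigr)=O(\varepsilon_1|\zeta|). \]
So for small $\varepsilon_1$, either $\Vert\phi\Vert\leq1/10$ or $\phi\in C_s(\varepsilon)$. View all the $N_e$ as subspaces of $\bigoplus_\gamma\R^p$. By (\ref{ortho}), we have $\Vert\Pi_e\Pi_{e'}\Vert\leq1/10$ for adjacent edges $e\neq e'$.

We try $Y=\sum_e\nu_e$, with $\nu_e\in N_e$. The equation becomes $\nu+K\nu=b$, where $(K\nu)_e=\sum\Pi_e\Pi_{e'}\nu_{e'}$ and the sum is over the six edges adjacent to $e$. On bounded families, $K$ has norm at most $6/10$. Take $\nu=\sum_{j\geq0}(-K)^jb$, and put $\mathcal Y_\tau(x)=Y_1$.

The series converges uniformly, and each of its terms involves finitely many $x_\gamma$. So $\mathcal Y$ is continuous in $(\tau,x)$. The construction commutes with the translations of the tree, so $\mathcal Y_\tau(x_\gamma)=Y_\gamma$. Finally, $K$ and $b$ are Lipschitz functions of $x$ for the distance
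\[ d_\tau(x,x')=\sup_\gamma\Vert x_\gamma-x'_\gamma\Vert . \]
Hence so is $\mathcal Y_\tau$, with a constant $c$ which does not depend on $\tau$.

\subsection*{Integration}
By Peano's theorem, the equation $\dot x=\mathcal Y_\tau(x)$ has a solution on $[0,1]$ through every point. By (\ref{linear}), if $x(\tau)$ is a solution, so is every $\rho_\tau(\gamma)^{-1}x(\tau)$. For two solutions, the function $d(\tau)=d_\tau(x(\tau),x'(\tau))$ therefore satisfies
\[ d(\tau)\leq d(\tau_0)+c\,\Bigl|\int_{\tau_0}^\tau d\,\Bigr| . \]
By Gronwall's lemma, two solutions which meet are equal. So the equation defines a continuous family of homeomorphisms $\Phi_\tau$ of $X$. By uniqueness again, $\Phi_\tau\circ\rho_0(\gamma)=\rho_\tau(\gamma)\circ\Phi_\tau$ for all $\gamma$.\qed

\end{document}
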